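# Dieudonné theory for reciprocity sheaves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over any perfect field, we classify reciprocity sheaves modulo $\mathbb A^1$-invariant sheaves. In characteristic $p$ they correspond to modules over the Cartier–Dieudonné–Raynaud ring, and in characteristic $0$ to dg modules over $\Omega^*_{k/\mathbb Z}$. In characteristic $0$ we deduce that every symbol is bounded and that the tensor product of reciprocity sheaves is associative. We also determine all $(r,s)$-symbols and the ramification filtration of every reciprocity sheaf.

## 0. Introduction

Let $k$ be a perfect field. Let $\mathbf{NST}\supset\mathbf{RSC}\supset\mathbf{HI}$ be the categories of Nisnevich sheaves with transfers, reciprocity sheaves, and $\mathbb A^1$-invariant sheaves. Kahn, Saito and Yamazaki introduced $\mathbf{RSC}$ to add unipotent groups, differential forms and wild ramification to Voevodsky's theory. Two basic questions are what exactly has been added, and whether the larger category has a tensor product.

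Koizumi's paper [K] concerns the second question. A *symbol* is a morphism $\beta:F_1\otimes\dots\otimes F_r\to F$ in $\mathbf{NST}$, with $F_i,F\in\mathbf{RSC}$. It is *bounded* if the conductor of $\beta(a_1,\dots,a_r)$ is at most the sum of the conductors of the $a_i$. The product of Rülling–Sugiyama–Yamazaki [RSY], which we write $F_1\odot\dots\odot F_r$, is the target of the universal bounded symbol.

### Previous results

- Following Ivorra–Rülling, [RSY] constructed $\odot$ as a *lax* monoidal structure. Associativity was left open.
- For the standard moduli on $\mathbb G_a$ and $\mathbb G_m$, the universal bounded symbol on $\mathbb G_a\otimes\mathbb G_m^{\otimes s}$ has target $\Omega^s$. This is in [RSY] for characteristic $\ne2,3,5$, and in [K] for characteristic $\ne2$. On $\mathbb G_a\otimes\mathbb G_a$ the target is $\mathcal O\oplus\Omega^1$ in characteristic $\neq 2$ [RSY].
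- Koizumi–Miyazaki [KM] constructed the de Rham–Witt sheaves in the same way for odd $p$.
- Merici–Saito [MS] proved cancellation for $\mathbb G_m$ and computed $\underline{\mathrm{Hom}}(\Omega^a,\Omega^b)$ in characteristic $0$.

Saito, Rülling–Saito and Binda–Rülling–Saito developed the cohomology and ramification theory of general reciprocity sheaves. To my knowledge, no classification was known in any characteristic. Literature other than [K] is cited from memory.

### New results

Define a graded ring $R$ and right ideals $J_n$ as follows.

- If $\operatorname{char}k=p$, then $R$ is the Cartier–Dieudonné–Raynaud ring. It is generated by $W(k),\mathsf F,V$ in degree $0$ and $d$ in degree $1$, subject to
$$\mathsf FV=V\mathsf F=p,\quad \mathsf Fa=\sigma(a)\mathsf F,\quad aV=V\sigma(a),\quad da=ad,\quad d^2=0,\quad \mathsf FdV=d.$$
Put $J_n=V^nR+dV^nR$.
- If $\operatorname{char}k=0$, then $R=\Omega^*_{k/\mathbb Z}\oplus\Omega^*_{k/\mathbb Z}\,d$, where $d^2=0$ and the graded commutator $[d,\omega]$ is the differential of $\omega$. Put $J_n=0$. In this case $W_n\Omega^q$ means $\Omega^q=\Omega^q_{-/\mathbb Z}$ for all $n\geq1$, and $[x]=x$ in $W_n=\mathbb G_a$.

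Let $\mathcal D$ be the category of right $R$-modules $M=\bigoplus_{q\ge0}M_q$ with $M_qR^j\subset M_{q-j}$, in which every element is killed by some $J_n$. Define $M:\mathbf{RSC}\to\mathcal D$ by
$$M_q(F)=\varinjlim_n\operatorname{Hom}(W_n\Omega^q,F).$$

**Theorem A.** *Let $k$ be any perfect field.*

1. *The functor $M$ is exact. For $F\in\mathbf{RSC}$,*
$$F\in\mathbf{HI}\iff M(F)=0\iff F(k)=F(\mathbb A^n_k)\text{ for all }n.$$
2. *$M$ has a fully faithful left adjoint and induces an equivalence*
$$\mathbf{RSC}/\mathbf{HI}\simeq\mathcal D.$$
3. *Every reciprocity sheaf lies in a functorial exact sequence $0\to F^u\to F\to F^h\to0$, where $F^h\in\mathbf{HI}$ and $F^u$ is a quotient of a direct sum of sheaves $W_n\Omega^q$.*

Thus de Rham–Witt forms account for all failure of $\mathbb A^1$-invariance. If $k$ is algebraic over $\mathbb Q$, then $\mathbf{RSC}/\mathbf{HI}$ is the category of nonnegative chain complexes of $k$-vector spaces.

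**Theorem B.** *Suppose $\operatorname{char}k=0$.*

1. *Every symbol is bounded.*
2. *The product $\odot$ is associative and makes $\mathbf{RSC}$ a closed symmetric monoidal category. For proper modulus pairs, $h_0(\mathcal X)\odot h_0(\mathcal Y)\cong h_0(\mathcal X\boxtimes\mathcal Y)$.*
3. *For $r\ge1$ and $s\ge0$,*
$$\mathbb G_a^{\odot r}\odot\mathbb G_m^{\odot s}\cong\bigoplus_{I\subset\{2,\dots,r\}}\Omega^{s+|I|}.$$
*The $I$-component of the universal symbol is $\prod_{i\notin I}x_i\,\bigwedge_{i\in I}dx_i\wedge d\log y_1\wedge\dots\wedge d\log y_s$. In particular, $\Omega^a\odot\Omega^b\cong\Omega^{a+b}\oplus\Omega^{a+b+1}$.*

**Theorem C.** *Suppose $\operatorname{char}k=0$. Let $K/k$ be finitely generated, let $\mathcal O_L=K[t]^h_{(t)}$ have fraction field $L$, and let $F\in\mathbf{RSC}$. Every $a\in F(L)$ is uniquely a finite sum*
$$a=a_0+g(t)+\sum_{j\ge1}h_j(t^{-j}),$$
*with $a_0\in F(\mathcal O_L)$, $g\in\underline{\mathrm{Hom}}(\mathbb G_m,F)(K)$ and $h_j\in\underline{\mathrm{Hom}}(\mathbb G_a,F)(K)$. For $n\ge1$, the motivic conductor of $a$ is at most $n$ if and only if $h_j=0$ for all $j\ge n$. Each step of the ramification filtration is an exact functor of $F$.*

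Theorem B(1) fails in odd characteristic $p$. The symbol $x^p\,d\log y$ violates Koizumi's relation (ST2), so it is unbounded by his main theorem. I make no claim about associativity in characteristic $p$.

**Borrowed ideas.** Using curves as a Dieudonné module goes back to Cartier and Bloch. Proposition 3.1 is an analogue of results on Bass's $NK$-groups by Cortiñas–Haesemeyer–Walker–Weibel and by Davis. Its proof adapts the Farrell–Hsiang induction used for the Farrell–Jones conjecture for $\mathbb Z^2$. Lemma 4.1 is the Hyodo–Kato presentation, as amended by Nakkajima. Lemma 2.4(a) and Theorem 4.2 are versions, without boundedness hypotheses, of [K, Theorem 4.6] and the theorem of [KM].

## 1. Conventions and quoted results

A *field* means a finitely generated extension of $k$. Sheaves are extended to essentially smooth schemes by colimits. Since $k$ is perfect, the henselian local ring of a smooth scheme at a codimension one point with residue field $K$ is $k$-isomorphic to $\mathcal O_L=K[t]^h_{(t)}$.

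We write $\mathbb G$ for the scheme $\mathbb A^1\setminus0$, and $\mathbb G_m$ for the sheaf of units. For a tuple $b$ of units, $d\log b$ is the product of the forms $d\log[b_i]$.

A symbol is the same as a family of multi-additive maps $\prod F_i(X_i)\to F(\prod X_i)$ compatible with finite correspondences in each variable. Symbols satisfy the projection formula [K, Lemmas 3.1 and 3.2].

For a proper modulus pair $\mathcal X=(\overline X,D)$ with interior $X$, let $h_0(\mathcal X)$ be its Suslin homology sheaf, denoted $h_0^{\rm Nis}$ in [K]. A section $a\in F(X)$ *has modulus* $\mathcal X$ if $a:\mathbb Z_{\rm tr}(X)\to F$ factors through the quotient $h_0(\mathcal X)$. Reciprocity means that every section has a modulus. One can then take $(\overline X,nD)$ with $n\gg0$, for any given $\mathcal X$.

We use the following published results. The first three are recalled in [K, §1].

**(Q1)** [KSY, S] The subcategory $\mathbf{RSC}\subset\mathbf{NST}$ is closed under subobjects, quotients and direct sums. For $F\in\mathbf{RSC}$ and connected smooth $X$, the map $F(X)\to F(k(X))$ is injective. Hence exactness in $\mathbf{RSC}$ can be tested on fields.

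**(Q2)** [KSY, S, RS] Each $F\in\mathbf{RSC}$ has a functorial extension $\widetilde F(X,D)\subset F(X\setminus D)$ to all modulus pairs, with $\widetilde F(X,\emptyset)=F(X)$. It is cube-invariant, functorial for admissible correspondences, and a Nisnevich sheaf on $X$. On a proper pair it consists of the sections with that modulus. For $S$ henselian local and essentially smooth,
$$H^1_{\rm Nis}\big(\mathbb P^1_S,\widetilde F_{(\mathbb P^1_S,\infty)}\big)=0.$$
The motivic conductor $c(a)$ of $a\in F(L)$ is the least $n$ such that $a\in\widetilde F(\operatorname{Spec}\mathcal O_L,n\{t=0\})$.

**(Q3)** [RY] Let $\mathbb W_m=1+\tau\mathcal O[\tau]/(\tau^{m+1})$, with $[x]=1-x\tau$ and $V_e[x]=1-x\tau^e$. Then
$$h_0(\mathbb P^1,(m+1)\infty)=\mathbb Z\oplus\mathbb W_m,$$
$$h_0(\mathbb P^1,(m+1)\infty+(m'+1)0)=\mathbb Z\oplus\mathbb G_m\oplus\mathbb W_m\oplus\mathbb W_{m'}.$$
The point $x$ has class $(1,[x])$, respectively $(1,x,[x],[x^{-1}])$.

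We also use the classical Artin–Hasse decomposition. The pro-group $\mathbb W_\bullet$ is a product of copies of $W_\bullet$, indexed by the integers $e\ge1$ invertible in $k$. The first factor is the quotient by the images of the $V_e$ for such $e>1$. In characteristic $0$, the decomposition is $\mathbb W_m\cong\mathbb G_a^m$, $[x]\mapsto(x,\dots,x^m)$.

**(Q4)** [KSY, including Rülling's appendices] The étale sheaves $W_n\Omega^q$ are reciprocity sheaves.

**(Q5)** [I, 0.2.2 and I.3] In characteristic $p$, the kernel of $W_m\Omega^q\twoheadrightarrow W_n\Omega^q$ is $\operatorname{im}V^n+\operatorname{im}dV^n$.

Over a field $K$, let $B_n\subset\Omega^*_K$ be the subgroup generated by the forms $a^{p^j}d\log a\,d\log b$ with $0\le j<n$. Let $Z_n$ be generated by $B_n$ and the forms $a^{p^n}d\log b$. For $\omega\in\Omega^q_K$ and $\eta\in\Omega^{q-1}_K$, we have in $W_{n+1}\Omega^q_K$
$$V^n\omega+dV^n\eta=0\ \Rightarrow\ \eta\in Z_n,\qquad V^n\omega=0\ \Rightarrow\ \omega\in B_n.$$

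The description of the kernel implies the following, which is clear in characteristic $0$.

**(G)** For a local ring $A$ of a smooth scheme, $W_n\Omega^q_A$ is additively generated by the forms $w\,d\log b$ and $dw\,d\log b$, with $w\in W_n(A)$ and $b_i\in A^\times$. If $A$ is a finite separable extension of a field $K$, one may take $b_i\in K^\times$.

**(Q6)** [I, I.2; BMS, §10.4] The complex $W_n\Omega^*$ of $k[x,y_1^{\pm1},\dots,y_q^{\pm1}]$ is graded by weights in $\mathbb Z[1/p]_{\ge0}\times\mathbb Z[1/p]^q$. For a prime $\ell\ne p$, the substitution $y_i\mapsto y_i^\ell$ multiplies the $y_i$-weight by $\ell$. For $\zeta\in\mu_\ell$, the substitution $x\mapsto\zeta x$ acts on $x$-weight $w$ by $[\zeta]^w$. The part of $y$-weight zero is
$$W_n\Omega^*_{k[x]}\otimes\textstyle\bigwedge(d\log y_1,\dots,d\log y_q).$$
The map $\rho\mapsto\rho[x]$ identifies $R/J_n$ with the part of $W_n\Omega^*_{k[x]}$ having weights in $p^{\mathbb Z}$. Explicitly, both are the direct sum of $W_n(k)\mathsf F^i$ and $W_n(k)\mathsf F^id$ for $i\ge0$, and of $V^iW_{n-i}(k)$ and $dV^iW_{n-i}(k)$ for $0<i<n$.

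In characteristic $0$ the analogous statements are elementary. The weights are integers, and $R$ is identified with the part of weight $1$.

## 2. Sections in one variable

From now on $F\in\mathbf{RSC}$. For smooth $Y$, put $F^Y=F(-\times Y)$.

**Lemma 2.1.** *Let $(\overline X,D)$ be a proper pair. An element of $\widetilde F(\overline X\times Y,D\times Y)$ has modulus $(\overline X,D)$ as a section of $F^Y$. Moreover, $F^Y\in\mathbf{RSC}$.*

*Proof.* The relations defining $h_0(\overline X,D)$ come from admissible correspondences from $Z\boxtimes(\mathbb P^1,\infty)$ to $(\overline X,D)$, with $Z$ smooth. Multiply these by $\mathrm{id}_Y$ and use cube-invariance of $\widetilde F$. This proves the first assertion.

Every section on $X\times Y$ has a modulus of the form $(\overline X,nD)\boxtimes(\overline Y,nE)$. So the first assertion implies the second. ∎

Define reciprocity sheaves
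$$NF=\ker(0^*:F^{\mathbb A^1}\to F),\qquad \gamma F=\underline{\mathrm{Hom}}(\mathbb G_m,F)\subset F^{\mathbb G},\qquad \alpha F=\underline{\mathrm{Hom}}(\mathbb G_a,F)\subset NF.$$
These operations are internal Homs, so they commute with one another. By definition, $F\in\mathbf{HI}$ if and only if $NF=0$. Applying (Q3) to each $F^Y$ gives
$$NF=\varinjlim_m\underline{\mathrm{Hom}}(\mathbb W_m,F),\qquad F^{\mathbb G}=F\oplus\gamma F\oplus N_+F\oplus N_-F. \tag{1}$$
Here $N_\pm F$ consists of the sections $a(x^{\pm1})$ with $a\in NF$. We write $a_\pm$ for the last two components of a section $a$ on $\mathbb G$.

**Lemma 2.2.** *The functors $N$ and $\gamma$ are exact and commute with direct sums. For $\mathcal O_L=K[t]^h_{(t)}$,*
$$F(L)=F(\mathcal O_L)\oplus\gamma F(K)\oplus N_-F(K). \tag{2}$$

*Proof.* Let $U$ be $\mathbb A^1_K$ or $\mathbb G_K$, with inclusion $j:U\to\mathbb P^1_K$. The injection $\widetilde F_{(\mathbb P^1_K,\infty)}\to j_*F_U$ has cokernel supported at finitely many closed points. So (Q2) gives $H^1(\mathbb P^1_K,j_*F_U)=0$. Also $R^1j_*F_U=0$, since fields have no higher Nisnevich cohomology. Hence $H^1(U,F)=0$.

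Testing on fields, we see that $F\mapsto F^{\mathbb G}$ is exact. It also commutes with sums. Both properties pass to its summands in (1).

Finally, Nisnevich Mayer–Vietoris gives an exact sequence
$$0\to F(\mathbb A^1_K)\to F(\mathbb G_K)\oplus F(\mathcal O_L)\to F(L)\to0.$$
Together with (1), this gives (2). ∎

In particular, $\mathbf{HI}=\ker N$ is a Serre subcategory.

**Lemma 2.3.** *Let $G\in\mathbf{NST}$, and let $f:G\to F$ be an additive morphism of the underlying sheaves. If $f$ commutes with traces for finite separable field extensions, then it commutes with all transfers.*

*Proof.* By (Q1) it suffices to treat traces for finite field extensions $K'/K$. By transitivity we may assume that $K'$ is the residue field of a closed point $z\in\mathbb A^1_K$.

The henselization at $z$ has a coefficient field over $k$. So any $a\in G(K')$ is the value at $z$ of a section $\tilde a$ on an affine Nisnevich neighbourhood $C$ of $z$.

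The scheme $S=\operatorname{Sym}_K^{[K':K]}C$ is smooth over $K$. Its universal divisor $Z$ is finite, flat and generically étale over $S$. By hypothesis, $f(Z^*\tilde a)-Z^*f(\tilde a)\in F(S)$ vanishes at the generic points, and hence vanishes. Evaluating at the $K$-point $[z]$ gives $f(\operatorname{Tr}a)=\operatorname{Tr}f(a)$. ∎

If $F$ is an étale sheaf, the hypothesis is automatic, because a trace becomes a sum of conjugates over a Galois closure. Applying this to the sheaves $F^Y$ shows that every multi-additive map of sheaves into such an $F$ is a symbol. In particular, $d\log$, products of forms and the operators in $R$ respect transfers.

**The action of zero-cycles.** For a torus $T$, the group $Z_0(T)$ is a commutative ring under convolution. It acts on $F(T)$ by
$$(z\cdot a)(x)=\sum_{\lambda\in z}a(\lambda x),$$
where the sum means pullback along the correspondence $z$ in the variable $\lambda$.

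Take $T=\mathbb G$. If $z$ has class $(e,u,w_+,w_-)$ in (Q3), its translate by $x$ has class
$$(e,\ ux^e,\ w_+[x],\ w_-[x^{-1}]). \tag{3}$$
Every class over $k$ is represented by a cycle. Choose one of class $(0,1,[1],0)$ at a sufficiently high level. Then (3) gives:

**(P)** Given finitely many sections $a$ of reciprocity sheaves on $\mathbb G$, there is a cycle $z$ of degree $0$ and norm $1$ with $z\cdot a=a_+$ for all of them. The same holds for $a_-$.

**Lemma 2.4.**

(a) *If $a(x,y)\in N\gamma F(k)$, with $y$ the multiplicative variable, then $a(x,x)\in N_+F(k)$.*

(b) *If $a\in\gamma^2F(k)$, then $a(x,x)=a(-1,x)$.*

*Proof.* In both cases put $b(x)=a(x,x)$.

(a) We have $b(\lambda x)=a(\lambda x,x)+a(\lambda x,\lambda)$. Sum over a cycle $z$ as in (P), chosen for $b$ and for $a$ in its first variable. This gives
$$b_+=b+\sum_{\lambda\in z}a(\lambda x,\lambda).$$
The last term extends to $\mathbb A^1$ and vanishes at $0$. Hence $b\in N_+F(k)$.

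(b) We have
$$b(\lambda x)=b(x)+a(\lambda,x)+a(x,\lambda)+b(\lambda).$$
Summing over cycles as in (P) shows that $b_+$ and $b_-$ are constant, hence zero. Since $b(1)=0$, we get $b\in\gamma F(k)$. The displayed identity now says that $a$ is antisymmetric. Thus $a(y,y^2)=2a(y,y)=0$.

Take the transfer along $y\mapsto x=y^2$. The norm of $y$ is $-x$, so $a(-x,x)=0$. Since $2a(-1,x)=0$, the claim follows. ∎

Replacing $F$ by $F^Y$ gives the same statements with parameters.

## 3. Detecting $\mathbb A^1$-invariance

**Proposition 3.1.** *If $NF(k)=N\gamma F(k)=0$, then $N^2F(k)=0$.*

*Proof.* Let $T=\mathbb G^2$, and let $\mathfrak a\subset Z_0(T)$ be the ideal of cycles of degree $0$. Let $B\subset F(T)$ be the submodule killed by $\mathfrak a^3$. It does not depend on coordinates on $T$.

By (P), every element of $N^2F(k)\subset F(T)$ is fixed by some element of $\mathfrak a$. Hence $B\cap N^2F(k)=0$, and it suffices to prove $B=F(T)$.

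*Step 1.* Let $\nu:\mathbb G\to T$ be a primitive cocharacter. Choose coordinates $(u,v)$ in which $\nu(\lambda)=(\lambda,1)$. Decomposing in the variable $u$ gives
$$F(T)=A_\nu\oplus N_+F(\mathbb G)\oplus N_-F(\mathbb G),\qquad A_\nu=(F\oplus\gamma F)(\mathbb G).$$
By the hypothesis and (1),
$$A_\nu=F(k)\oplus\gamma F(k)^{\oplus2}\oplus\gamma^2F(k).$$
By multiplicativity, a cycle of degree $0$ maps each of these three terms into the sum of the preceding ones. Thus $A_\nu\subset B$.

*Step 2.* Fix $a\in F(T)$. Choose $n\geq1$ such that $a$ has modulus $n$ times the toric boundary of $\mathbb P^1\times\mathbb P^1$. For primitive $\nu=(i,j)$, put $|\nu|=|i|+|j|$. We claim that
$$[\nu(\mu_\ell)]\cdot a\in B\quad\text{for every prime }\ell\ge n|\nu|\text{ invertible in }k. \tag{4}$$

The map $(\lambda,t)\mapsto\nu(\lambda)t$ extends to $\mathbb P^1\times T\to\mathbb P^1\times\mathbb P^1$. It pulls the boundary back to $|\nu|(0+\infty)\times T$. By Lemma 2.1, the section $\lambda\mapsto a(\nu(\lambda)t)$ of $F^T$ has modulus $n|\nu|(0+\infty)$.

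Both Witt components of the cycle $[\mu_\ell]$ equal $1-\tau^\ell$, which is trivial at this modulus. So, without changing its action on $a$, we may replace $[\mu_\ell]$ by a cycle with the same degree and norm whose Witt components vanish to arbitrarily high level. By (3), such a cycle kills the two $N_\pm$-components of $a$ and preserves $A_\nu$. This proves (4).

*Step 3.* Let $\ell\ge4n^2$ be a prime invertible in $k$. Every line in $\mathbb F_\ell^2$ is spanned by a primitive vector $\nu\in\mathbb Z^2$ with $|\nu|\le2\sqrt\ell$. Indeed, the square $[0,\sqrt\ell]^2$ contains more than $\ell$ lattice points, so two of them agree modulo the line. Take their difference and divide by the gcd of its entries, which is prime to $\ell$.

By (4), we therefore have $[C]\cdot a\in B$ for each of the $\ell+1$ subgroups $C\subset T[\ell]$ of order $\ell$. For any two distinct such subgroups $C',C''$, we have in $Z_0(T)$
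$$\ell\,[1]=\sum_C[C]-[T[\ell]]=\sum_C[C]-[C'][C''].$$
Hence $\ell a\in B$. Using two different primes gives $a\in B$. ∎

Call $G\in\mathbf{RSC}$ an *$\mathcal O$-module* if it is a module over the ring object $\mathbb G_a$ of $\mathbf{NST}$. The sheaf $\alpha F$ is an $\mathcal O$-module. If $G$ is one, so is $G^Y$.

**Proposition 3.2.** *If $G$ is an $\mathcal O$-module and $G(\mathbb A^n_k)=0$, then $G$ vanishes on all fields of transcendence degree at most $n$.*

*Proof.* We first show that $G(K)=0$ implies $G(K')=0$ for $K'/K$ finite separable. Let $K''$ be a Galois closure. For $h\in G(K'')$ and $u\in K''$, the sum $\sum_\sigma\sigma(u)\sigma(h)$ is the restriction of $\operatorname{Tr}(uh)\in G(K)=0$. Letting $u$ run through a basis gives $h=0$. Thus $G(K'')=0$. Now choose $u$ with $\operatorname{Tr}_{K''/K'}u=1$. Every $h\in G(K')$ equals $\operatorname{Tr}_{K''/K'}(uh)=0$.

This settles $n=0$. Let $n\ge1$. By induction applied to $G^{\mathbb A^1}$, we have $G(\mathbb A^1_K)=0$, and hence $G(K)=0$, for every $K$ of transcendence degree less than $n$.

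For such $K$, (1) shows that every $a\in G(\mathbb G_K)$ satisfies $a(xy)=a(x)+a(y)$. Apply this to $a$, $xa$ and $x^2a$. In the $K(x,y)$-vector space $G(K(x,y))$ we obtain
$$x^i(y^i-1)\,a(x)+y^i(x^i-1)\,a(y)=0\qquad(i=1,2).$$
The determinant is $xy(x-1)(y-1)(y-x)\ne0$. So $a(x)$ vanishes in $G(K(x,y))$, and hence on $\mathbb G_K^2$ by (Q1). Restricting to $y=1$ gives $a=0$. Thus $G(\mathbb G_K)=0$ for all such $K$.

Apply (2) at each closed point of $\mathbb A^1_K$. Its residue field again has transcendence degree less than $n$, so $G(L)=G(\mathcal O_L)$ there. By Nisnevich gluing, every section of $G$ on a dense open subset of $\mathbb A^1_K$ extends to $\mathbb A^1_K$. Hence $G(K(t))=0$.

Since $k$ is perfect, every field of transcendence degree $n$ is finite separable over such a $K(t)$. The first paragraph finishes the proof. ∎

**Theorem 3.3.** *The following are equivalent:*

1. *$F\in\mathbf{HI}$.*
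2. *$F(k)=F(\mathbb A^n_k)$ for all $n$.*
3. *$N\gamma^qF(k)=0$ for all $q\geq 0$.*

*Proof.* Condition 1 implies condition 3, because $N\gamma^q=\gamma^qN$.

Assume condition 3. Applying Proposition 3.1 to $N^{r-1}\gamma^qF$ shows, by induction on $r$, that $N^r\gamma^qF(k)=0$ for all $r\ge1$ and $q\ge0$. Since $F(\mathbb A^n)=\bigoplus_r N^rF(k)^{\oplus\binom nr}$, condition 2 follows.

Assume condition 2. Then $\alpha F(\mathbb A^n)\subset NF(\mathbb A^n)=0$ for all $n$. So $\alpha F=0$ by Proposition 3.2 and (Q1). Each $\mathbb W_m$ is an iterated extension of copies of $\mathbb G_a$, so (1) gives $NF=0$. ∎

## 4. Symbols and de Rham–Witt forms

**Lemma 4.1.** *Let $K$ be a field and $q\ge1$. Let $P_n$ be the quotient of*
$$\big(W_n(K)\otimes\textstyle\bigwedge^qK^\times\big)\oplus\big(W_n(K)\otimes\bigwedge^{q-1}K^\times\big),$$
*with generators written $\langle w;b\rangle$ and $\langle w;b\rangle'$, by the relations*
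$$\langle V^i[a];a,b\rangle=p^i\langle V^i[a];b\rangle',\qquad\langle V^i[a];a,b'\rangle'=0 \tag{5}$$
*for $a\in K^\times$ and $0\le i<n$. Then $\langle w;b\rangle\mapsto w\,d\log b$ and $\langle w;b\rangle'\mapsto dw\,d\log b$ define an isomorphism $P_n\cong W_n\Omega^q_K$.*

In characteristic $0$, only $i=0$ occurs and $p^0=1$. For $q=1$ the second relation is absent.

*Proof.* The relations hold for forms, since $V^i[a]\,d\log a=V^id[a]=p^i\,dV^i[a]$ and this form is closed. Surjectivity is (G). We prove injectivity by induction, starting from $P_0=0$. In characteristic $0$ only the first step is needed, with $B_0=0$ and $Z_0=\Omega^*_K$.

Writing $K$ as a quotient of $\mathbb Z[K^\times]$ presents $\Omega^j_K$ as $K\otimes\bigwedge^jK^\times$ modulo the elements $\sum n_ia_i\otimes(a_i\wedge b)$ with $n_i\in\mathbb Z$ and $\sum n_ia_i=0$. The map $a\mapsto V^n[a]$ is additive in $W_{n+1}(K)$. So (5) gives a well-defined surjection
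$$\theta:\Omega_K^q\oplus\Omega_K^{q-1}\to\ker(P_{n+1}\to P_n),$$
$$\theta(a\,d\log b,0)=\langle V^n[a];b\rangle,\qquad\theta(0,a\,d\log b)=\langle V^n[a];b\rangle'.$$
Its composite to $W_{n+1}\Omega_K^q$ is $V^n+dV^n$.

We have $V^n[a^{p^j}]=p^jV^{n-j}[a]$. Hence, for $j<n$,
$$\langle V^n[a^{p^j}];a,b\rangle=p^n\langle V^{n-j}[a];b\rangle'=0,\qquad\langle V^n[a^{p^j}];a,b'\rangle'=0.$$
Also $\langle V^n[a^{p^n}];b\rangle'=\langle V^n[a^{p^n}];a,b\rangle$. These identities show that $\theta(B_n,0)=0$ and $\theta(0,Z_n)\subset\theta(\Omega^q_K,0)$.

By the two implications in (Q5), the image of $\theta$ injects into $W_{n+1}\Omega^q_K$. This completes the induction. ∎

**Theorem 4.2.** *Composition with the symbol $w\,d\log b$ gives an isomorphism*
$$M_q(F)\ \xrightarrow{\ \sim\ }\ \varinjlim_n\operatorname{Hom}(W_n\otimes\mathbb G_m^{\otimes q},F).$$

*Proof.* We may assume $q\ge1$. By (Q3), a morphism out of $\mathbb W_m$ or $W_n$ is determined by its value on the section $[x]$ over $\mathbb G$.

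*Injectivity.* Suppose $f$ kills all $w\,d\log b$. Then it kills $d[x]\,d\log b=[x]\,d\log x\,d\log b$, and hence all $dw\,d\log b$. By (G), $f=0$.

*Surjectivity.* Let $\varphi:W_n\otimes\mathbb G_m^{\otimes q}\to F$ be a symbol. We also regard it as a symbol on big Witt vectors.

It is alternating in the multiplicative variables. This follows from Lemma 2.4(b), because either $-1=1$ in $k$ or $2$ is invertible on $W_n$.

By Lemma 2.4(a) and (1), applied to $\gamma^{q-1}F$, there is for some $e_0$ a symbol $\psi:\mathbb W_{e_0}\otimes\mathbb G_m^{\otimes(q-1)}\to F$ with
$$\psi([x];b)=\varphi([x];x,b).$$
It is also alternating. For every $e\ge1$ we have
$$\varphi([x];x^e,b)=e\,\psi([x];b),\qquad\psi([x];x^e,b')=0.$$
Take the transfer along $x\mapsto a=x^e$. It sends $[x]$ to $V_e[a]$, so the projection formula gives
$$\varphi(V_e[a];a,b)=e\,\psi(V_e[a];b),\qquad\psi(V_e[a];a,b')=0. \tag{6}$$

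If $e>1$ is invertible in $k$, then $\varphi\circ V_e=0$, and $e$ is invertible on Witt vectors. So (6) gives $\psi\circ V_e=0$. After enlarging $n$, the symbol $\psi$ therefore factors through $W_n$.

For $e=p^i$, the identities (6) are the relations (5). Lemma 4.1 now gives, for every field $K$, a map $f:W_n\Omega^q_K\to F(K)$ with
$$f(w\,d\log b)=\varphi(w;b),\qquad f(dw\,d\log b)=\psi(w;b).$$
By (G), it sends $W_n\Omega^q_A$ into $F(A)\subset F(\operatorname{Frac}A)$ for each local ring $A$ of a smooth scheme, and is given there by the same formulas. These maps therefore glue and commute with all pullbacks.

Finally, let $K'/K$ be finite separable. By (G), we may check compatibility with the trace on generators with $w\in W_n(K')$ and $b_i\in K^\times$. There it is the projection formula for $\varphi$ and $\psi$. By Lemma 2.3, $f$ is a morphism in $\mathbf{NST}$. ∎

## 5. Proof of Theorem A

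By Theorem 4.2, (1) and the Artin–Hasse decomposition, there is a natural isomorphism
$$N\gamma^qF(k)\cong\bigoplus_{e\ge1,\ e\in k^\times}M_q(F).$$
So Lemma 2.2 shows that $M$ is exact and commutes with direct sums. Theorem 3.3 then gives **part 1**.

By (Q5),
$$\operatorname{Hom}(W_n\Omega^r,F)=\{m\in M_r(F):mJ_n=0\}. \tag{7}$$

**Lemma 5.1.** *For $q,r\ge0$, the map $(R/J_n)^{r-q}\to M_q(W_n\Omega^r)$ is bijective.*

*Proof.* By Theorem 4.2, an element $f$ of the target is determined by the form
$$\omega=f([x]\,d\log y_1\cdots d\log y_q)\quad\text{on }\mathbb A^1\times\mathbb G^q.$$
Let $\ell$ be a prime invertible in $k$. The substitution $y_i\mapsto y_i^\ell$ is injective on forms, being an étale cover. It multiplies $y_i$-weights by $\ell$ and sends $\omega$ to $\ell\omega$. Since $\omega$ has finitely many weights, all its $y_i$-weights are zero.

Moreover, $\omega$ vanishes at $y_i=1$ for each $i$. So (Q6) gives $\omega=\eta(x)\,d\log y_1\cdots d\log y_q$ for a unique $\eta\in W_n\Omega^{r-q}_{k[x]}$.

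Over $k(\mu_\ell)$ we have $\sum_{\zeta\in\mu_\ell}[\zeta x]=0$, so $\sum_\zeta\eta(\zeta x)=0$. Thus no weight of $\eta$ is divisible by $\ell$. This holds for every such $\ell$, so the weights lie in $p^{\mathbb Z}$, or equal $1$ in characteristic $0$.

By (Q6), $\eta=\rho[x]$ for a unique $\rho\in(R/J_n)^{r-q}$. Operators in $R$ commute with right multiplication by $d\log y_i$. Hence $\rho$ is the unique preimage of $f$. ∎

Thus $M(W_n\Omega^r)$ is the object of $\mathcal D$ freely generated by one element of degree $r$ killed by $J_n$. These objects generate $\mathcal D$. By (7), whenever $P$ is a direct sum of sheaves $W_n\Omega^r$,
$$\operatorname{Hom}(P,F)\xrightarrow{\sim}\operatorname{Hom}_{\mathcal D}(M(P),M(F)). \tag{8}$$

Given $E\in\mathcal D$, choose a presentation $M(P_1)\to M(P_0)\to E\to0$ with $P_0,P_1$ of this form. By (8), the first map comes from a unique map $P_1\to P_0$. Let $U(E)$ be its cokernel.

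By (8) again, $U(E)$ represents $F\mapsto\operatorname{Hom}(E,M(F))$. So $U$ is left adjoint to $M$. Since $M$ is exact, the unit $E\to MU(E)$ is an isomorphism, and $U$ is fully faithful.

The counit $UM(F)\to F$ becomes an isomorphism after applying $M$. By part 1, its kernel and cokernel lie in $\mathbf{HI}$. Hence $M$ and $U$ induce inverse equivalences between $\mathbf{RSC}/\mathbf{HI}$ and $\mathcal D$. This proves **part 2**.

For **part 3**, take $F^u$ to be the image of the counit. ∎

## 6. Characteristic zero

Assume now that $\operatorname{char}k=0$. Then $NF=\bigoplus_{j\ge1}\alpha F$ via $(h_j)\mapsto\sum h_j(x^j)$. So for $r\ge1$ the functor $\alpha^r\gamma^s$ is exact, commutes with sums and kills $\mathbf{HI}$.

For $I\subset\{1,\dots,r\}$, put $e_I=\prod_{i\notin I}x_i\bigwedge_{i\in I}dx_i$. Then
$$\alpha^r\gamma^s\Omega^q(Y)=\bigoplus_I\Omega^{q-s-|I|}(Y)\,e_I\,d\log y_1\cdots d\log y_s. \tag{9}$$
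Indeed, additivity forces weight $1$ in each $x_i$, and the variables $y_i$ are treated as in Lemma 5.1. Conversely, the displayed forms are multi-additive, so they define symbols by Lemma 2.3.

### Conductors

We use the standard estimate (compare [RS, §6])
$$c(\omega)\le j+1\quad\text{for }\omega\in t^{-j}\Omega^q_{\mathcal O_L}(\log t),\ j\geq 0. \tag{10}$$

Here is the argument for absolute forms. Such an $\omega$ is a sum of pullbacks of forms $\omega_0=ux^{-j}d\log y$ or $ux^{-j}d\log x\,d\log y$, under maps sending $x$ to $t$ and $u,y_i$ to units. On the corresponding product of projective lines, let $D$ be the toric boundary with multiplicity $j+1$ at $x=0$, multiplicity $2$ at $u=\infty$, and multiplicity $1$ elsewhere.

On a normal projective curve $C$ over a field, not mapping into $D$, the form $\omega_0$ pulls back into $\Omega^q(\log D_C)(D_C-D_{C,\rm red})$. If $f\equiv1\bmod D_C$, then $\omega_0\wedge d\log f$ is regular along $D_C$. The residue theorem gives $\omega_0(\operatorname{div}f)=0$. Thus $\omega_0$ has modulus $D$, and (10) follows by pullback.

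**Lemma 6.1.** *For $\Phi\in\alpha^r\gamma^sF(\mathcal O_L)$ and $j_1,\dots,j_r\ge1$,*
$$c\big(\Phi(t^{-j_1},\dots,t^{-j_r};t,\dots,t)\big)\le1+j_1+\dots+j_r.$$

*Proof.* Suppose $r\ge1$. By Theorem A(3), there is a map $P\to F$ with cokernel in $\mathbf{HI}$, where $P$ is a direct sum of sheaves $\Omega^q$. Then $\alpha^r\gamma^sP\to\alpha^r\gamma^sF$ is an epimorphism, so $\Phi$ lifts over the henselian ring $\mathcal O_L$. Morphisms do not increase conductors. The claim now follows from (9) and (10).

Suppose $r=0$. The case $s=0$ is trivial, and Lemma 2.4(b) reduces the remaining cases to $s=1$. Put $S=\operatorname{Spec}\mathcal O_L$ and $A=\widetilde F(\mathbb P^1_S,0+\infty)$. By Lemma 2.1 and (Q3),
$$F(S)\subset A\subset F(S)\oplus\gamma F(S).$$

Let $a\in F(\mathbb G_S)$. By (Q2) and Mayer–Vietoris, $a=a_1+a_2$ with $a_1\in F(\mathbb A^1_S)$ and $a_2\in\widetilde F(\mathbb P^1_S\setminus0,\infty)$. Interchanging $0$ and $\infty$, we can also write $a_2=a_3+a_4$ with $a_3\in F(\mathbb P^1_S\setminus0)$ and $a_4\in\widetilde F(\mathbb A^1_S,0)$. Then $a_4=a_2-a_3$ lies in $A$, by gluing.

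Hence $F(\mathbb G_S)=A+N_+F(S)+N_-F(S)$. Comparison with (1) gives $A=F(S)\oplus\gamma F(S)$. So $\Phi\in A$, and pulling back along the section $t:S\to\mathbb P^1_S$ gives $c(\Phi(t))\le1$. ∎

**Proof of Theorem C.** The expansion is (2). If $h_j=0$ for $j\ge n$, then $c(a)\le n$ by Lemma 6.1.

Conversely, suppose $c(a)\le n$. The quotient $\widetilde F_{(\mathbb P^1_K,n0+\infty)}/\widetilde F_{(\mathbb P^1_K,\infty)}$ is supported at $0$, and $a$ defines a section of it. By (Q2), there is $a'\in\widetilde F(\mathbb P^1_K,n0+\infty)$ with $a-a'\in F(\mathcal O_L)$. By Lemma 2.1 and (Q3), the component $a'_-$ factors through $\mathbb W_{n-1}$. This says that $h_j=0$ for $j\ge n$.

The $n$-th step of the filtration is therefore
$$F(\mathcal O_L)\oplus\gamma F(K)\oplus\alpha F(K)^{\oplus(n-1)},$$
which is exact in $F$. The zeroth step $F(\mathcal O_L)$ is also exact. ∎

### Proof of Theorem B

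**Part 1.** Let $\beta$ be a symbol and let $a_i\in F_i(L)$. If all $c(a_i)=0$, then $\beta(a_1,\dots,a_r)\in F(\mathcal O_L)$.

Otherwise, expand each $a_i$ by Theorem C and multiply out. Each resulting term has the form treated in Lemma 6.1. The section $\Phi$ is obtained by composing $\beta$ with the chosen coefficients $a_0$, $g$ or $h_j$ of the various $a_i$. An exponent $j$ coming from $a_i$ satisfies $j\le c(a_i)-1$. Therefore
$$c\big(\beta(a_1,\dots,a_r)\big)\le1+\sum_i\max\{c(a_i)-1,0\}\le\sum_ic(a_i).$$

**Part 2.** We use [K, Theorem 3.5], in the notation of that paper. Let $G_i$ be cube-invariant modulus presheaves with associated reciprocity sheaves $F_i$. Then a symbol on $\bigotimes F_i$ factors through the quotient $h_0^{\rm Nis}(\bigotimes G_i)$ if and only if it is bounded for the conductors defined by the $G_i$.

Those conductors are at least the motivic ones, by the unit maps $G_i\to\widetilde F_i$. So by part 1, every symbol factors. Consequently, for any choice of the $G_i$,
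$$h_0^{\rm Nis}\big(\textstyle\bigotimes G_i\big)\text{ is the largest quotient of }\bigotimes F_i\text{ lying in }\mathbf{RSC}. \tag{11}$$
The choice $G_i=\widetilde F_i$ is the definition of $F_1\odot\dots\odot F_r$. Taking for $G_1,G_2$ the cube-invariant quotients of $\mathbb Z_{\rm tr}(\mathcal X)$ and $\mathbb Z_{\rm tr}(\mathcal Y)$ gives $h_0(\mathcal X\boxtimes\mathcal Y)$. This proves the Künneth formula.

For associativity, let $\beta:F_1\otimes F_2\otimes F_3\to F$ be a symbol. Each section of $F_3$ on a smooth $Y$ gives a map $F_1\otimes F_2\to F^Y$. By Lemma 2.1 and (11), this map factors through $F_1\odot F_2$. Hence $\beta$ factors through $(F_1\odot F_2)\otimes F_3$, and then through $(F_1\odot F_2)\odot F_3$ by (11).

The same argument applies to the other bracketing. Both are therefore the same quotient $F_1\odot F_2\odot F_3$ of $F_1\otimes F_2\otimes F_3$. The unit $\mathbb Z$, the symmetry and the coherence axioms descend from $\mathbf{NST}$ to these quotients. The right adjoint of $-\odot G$ sends $F$ to the sum of all reciprocity subsheaves of $\underline{\mathrm{Hom}}(G,F)$, so the structure is closed.

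**Part 3.** By (11) and Yoneda's lemma, we must show that
$$\bigoplus_{I\subset\{2,\dots,r\}}M_{s+|I|}(F)\to\alpha^r\gamma^sF(k),\qquad(f_I)\mapsto\sum_If_I(e_I\,d\log y)$$
is bijective for every $F$.

Both sides are exact in $F$, commute with sums and vanish on $\mathbf{HI}$. So we may replace $F$ by $UM(F)$, which is the cokernel of a map between direct sums of sheaves $\Omega^q$. This reduces us to $F=\Omega^q$.

In that case, Lemma 5.1 and (9) reduce the claim to the following: the forms $e_I$ and $de_I$ with $1\notin I$ are a $\mathbb Q$-basis of the span of all the $e_I$. This holds because $de_I$ equals $e_{I\cup\{1\}}$ plus a combination of forms $e_{I'}$ with $1\notin I'$.

The formula for $\Omega^a\odot\Omega^b$ follows from the cases $r=1,2$ and associativity. ∎
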